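\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rmq}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title[Simple loops and noncrossing partitions of extra-large type]{On twisting numbers of simple loops and noncrossing partitions of extra-large type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the poset $[1,c]_T$ of generalized noncrossing partitions is a lattice for every Coxeter element $c$ in every Coxeter group of extra-large type (all labels at least $4$, possibly infinite), in arbitrary finite rank. For irreducible groups which are neither finite, affine nor universal, the lattice property had been proven only in rank three. We remove the braid relations one at a time, using a twisting number attached to simple loops in a punctured disc. Together with a theorem of O'Brien, this shows that every Artin--Tits group of extra-large type is a quasi-Garside group. We also show that the label $2$ cannot be allowed, even if all other labels are infinite. The case of labels at least $3$ remains open.
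\end{abstract}

\section{Words of simple loops}\label{sec_1}

Let $S=\{s_1,\dots,s_n\}$ and let $U=\langle S\mid s^2=1,\ s\in S\rangle$ be the universal Coxeter group. We identify the elements of $U$ with \emph{words}, by which we mean words in $S$ with no two equal consecutive letters.

Let $D$ be a closed disc with $n$ punctures, and let $*$ be an arc of $\partial D$, which serves as a base point. Choose disjoint cuts $\lambda_1,\dots,\lambda_n$ joining the punctures to $\partial D$, so that $*,\lambda_1,\dots,\lambda_n$ occur in this order along $\partial D$. The group $F=\pi_1(D,*)$ is free on generators $x_1,\dots,x_n$ dual to the cuts, with boundary loop $x_1\cdots x_n$. It maps onto $U$ by $x_i\mapsto s_i$. A \emph{braid automorphism} of $F$ is one induced by a homeomorphism of $D$ fixing $\partial D$ pointwise. By Artin's theorem~\cite{Artin}, these are the automorphisms which fix $x_1\cdots x_n$ and send each $x_i$ to a conjugate of some $x_j$. They descend to $U$.

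A \emph{compatible pair} is a pair of words of the form
$$(X,Y)=\bigl(\beta(s_1\cdots s_i),\ \beta(s_{i+1}\cdots s_j)\bigr),\qquad 0<i<j\leq n,$$
where $\beta$ is a braid automorphism. Its members are called \emph{simple loops}. They are represented by two disjoint embedded arcs in $D$ with ends on $*$, the ends of $X$ preceding those of $Y$. This topological model goes back to Bessis~\cite{Bessis_free}.

Let $I=\{s,t\}$ be a two-element subset of $S$, with $s$ before $t$ in the order $s_1,\dots,s_n$. The symbols of $(S\cup\{*\})\setminus I$ fall into two \emph{sides} of $I$: those strictly between $s$ and $t$ are \emph{inner}, and the others, including $*$, are \emph{outer}. For a word $u$ in $I$, of length $|u|$, set $\iota(u)=|u|$ if $u$ begins with $s$, and $\iota(u)=-|u|$ otherwise. This is a bijection from $\langle s,t\rangle\subseteq U$ to $\mathbb Z$, and $\iota(uv)=\iota(u)+(-1)^{|u|}\iota(v)$.

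Given a word $X$, write
$$*X*=y_0\,u_1\,y_1\cdots u_k\,y_k,$$
where $y_i\notin I$ and the $u_i$ are possibly empty words in $I$. The triples $(y_{i-1},u_i,y_i)$ are the \emph{$I$-passages} of $X$. The \emph{length} of a passage $(x,u,y)$ is $|u|$. The passage is \emph{transverse} if either $|u|$ is odd and $x,y$ are on the same side of $I$, or $|u|$ is even and $x,y$ are on opposite sides. Its \emph{type} is then $\iota(u)$ if $x$ is outer, and $-\iota(u)$ if $x$ is inner. The types of the transverse $I$-passages are called the \emph{$I$-types} of $X$.

The \emph{position} of $y_i$ is the integer $\iota(u_1\cdots u_i)$. We say that $y_i$ is \emph{misplaced} if it is outer with odd position, or inner with even position. The first misplaced symbol is the one which ends the first transverse passage. Its position is the \emph{twisting number} $\Phi_I(X)$. It is the sum of the type of that passage and the position of the symbol which begins it. If there is no transverse $I$-passage, we say that $X$ \emph{avoids} $I$, and $\Phi_I(X)$ is undefined.

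For $I=\{s_i,s_j\}$ with $i<j$, let $\sigma_I$ be the automorphism of $F$ given by
$$x_i\mapsto x_ix_jx_i^{-1},\qquad x_j\mapsto x_i,\qquad x_k\mapsto (x_ix_j^{-1})\,x_k\,(x_ix_j^{-1})^{-1}\quad (i<k<j),$$
the other generators being fixed. It fixes $x_1\cdots x_n$, so it is a braid automorphism. It is one of the generators of Birman, Ko and Lee~\cite{BKL}.

\begin{lemma}\label{lem_twist}
The word $\sigma_I^k(X)$ is obtained from $X$ by changing only the middle words of the transverse $I$-passages. These passages stay transverse, and their types increase by $2k$. In particular $\Phi_I(\sigma_I^k(X))=\Phi_I(X)+2k$ if $X$ does not avoid $I$, and $\sigma_I(X)=X$ if it does.
\end{lemma}

\begin{proof}
In $U$, the automorphism $\sigma_I$ fixes the outer letters and sends an inner letter $x$ to $st\,x\,ts$. It fixes the words of even length in $I$, and multiplies those of odd length by $st$ on the left. Set $[x]=1$ if $x$ is inner and $[x]=0$ otherwise. The middle word of a passage $(x,u,y)$ is thus replaced by $(st)^ru$, where $r=[y]-[x]$ if $|u|$ is even and $r=1-[x]-[y]$ if $|u|$ is odd. Hence $r=0$ if the passage is not transverse. If it is transverse, then $r=1$ for $x$ outer and $r=-1$ for $x$ inner, so the type increases by $2$. No cancellation occurs between $x$ and $y$, since a transverse passage of length $0$ has $x\neq y$. This settles $k=1$, and the general case follows.
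\end{proof}

The next proposition contains all the topology that we need.

\begin{prop}\label{prop_strip}
There is a sign $\eta_I$ such that the following hold for every compatible pair $(X,Y)$.
\begin{enumerate}
\item Every $I$-passage of $X$ or $Y$ of length at least $3$ is transverse.
\item If each of $\tau,\tau'$ is an $I$-type of $X$ or of $Y$, then $|\tau-\tau'|\leq 2$. If moreover $\tau$ is even, then $|\tau-\tau'|\leq 1$.
\item If neither $X$ nor $Y$ avoids $I$, then $0\leq \eta_I\bigl(\Phi_I(Y)-\Phi_I(X)\bigr)\leq 2$.
\end{enumerate}
\end{prop}

\begin{proof}
Cutting $D$ along the $\lambda_i$ gives a disc $P$. Its boundary contains disjoint \emph{edges} labelled $*,s_1,\dots,s_n$, in this cyclic order. The edge $s_i$ consists of the two banks of $\lambda_i$, and $D$ is recovered by folding each such edge at its midpoint.

Isotope the two arcs so that they cross the cuts as few times as possible. They break into disjoint segments in $P$. No segment has both ends on one edge $s_i$. Indeed, an innermost such segment would either have both ends on one bank, contradicting minimality, or join the two points nearest to the puncture and close up into a circle. Hence the sequences of cuts crossed by the arcs spell the words $X$ and $Y$.

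Take copies $P_k$ of $P$, for $k\in\mathbb Z$. For $u\in\langle I\rangle$ and $a\in I$, glue $P_{\iota(u)}$ to $P_{\iota(ua)}$ along the edge $a$, by the folding map. The result is an infinite strip $\Sigma$ in which the $P_k$ occur in order. One boundary line of $\Sigma$, the \emph{top}, contains the outer edges of $P_k$ for $k$ even and the inner edges of $P_k$ for $k$ odd. The other line, the \emph{bottom}, contains the remaining unglued edges. The group $\langle I\rangle$ acts on $\Sigma$. Its elements of even length translate the indices by even integers. The element $s$ exchanges top and bottom and sends $P_k$ to $P_{1-k}$.

The $I$-passages of $X$ and $Y$ lift to pairwise disjoint arcs in $\Sigma$. A passage is transverse exactly when its lifts join the top to the bottom. In that case, a lift starting on the top in $P_i$ reaches the bottom in $P_{i+\tau}$, where $\tau$ is the type. The indices $i$ of the lifts of a given transverse passage fill at least one parity class. If $\tau$ is even they fill both, as one sees by applying $s$.

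(1) A lift of a non-transverse passage of length $\ell$ has both ends on one boundary line, in $P_i$ and $P_{i+\ell}$ say. If $\ell\geq 3$, then $i<i+2<i+\ell<i+\ell+2$, so this lift meets its translate by $2$. This is impossible.

(2) Consider lifts of types $\tau,\tau'$ with top indices $i,i'$. They are disjoint, so $i'<i$ implies $i'+\tau'\leq i+\tau$, and symmetrically. Choosing $i\in\{i'+1,i'+2\}$ gives $\tau'\leq\tau+2$, and by symmetry $\tau\leq\tau'+2$. If $\tau$ is even, we may choose $i=i'\pm1$, which gives $|\tau-\tau'|\leq 1$.

(3) Fold every edge of the top other than the edges $*$ onto itself. The result is still a strip, on which the translation by $2$ acts. The part of $X$ which runs up to the end of its first transverse passage lifts to an embedded arc $\widetilde X$ in this strip, joining the edge $*$ of $P_0$ to the bottom in $P_{\Phi_I(X)}$. Define $\widetilde Y$ similarly. These two arcs and their translates are pairwise disjoint.

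Along the top, either $\widetilde Y$ starts between $\widetilde X$ and its translate by $2$, or the same holds with $X$ and $Y$ exchanged. Which case occurs does not depend on the pair, since the ends of $X$ always precede those of $Y$ on $*$. The arcs reach the bottom in the same order. This gives $\Phi_I(X)\leq\Phi_I(Y)\leq\Phi_I(X)+2$ in the first case, and the same inequalities with $X$ and $Y$ exchanged in the second.
\end{proof}

We now compare two distinct two-element subsets $I,J$ of $S$. We say that $J$ \emph{meets} $I$ if they share a letter, or if the letters of $J$ lie on opposite sides of $I$. This relation is symmetric. Suppose that $I=\{a,b\}$ and $J=\{b,d\}$, with no assumption on the order of these letters. A $J$-passage $(x,bdb,y)$ \emph{faces} $I$ if $x$ is on the same side of $J$ as $a$. All transverse $J$-passages facing $I$ have the same type, which is $3$ or $-3$.

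A \emph{substitution at $J$} replaces the middle word of one $J$-passage by another word in $J$, both words having length at least $3$.

\begin{lemma}\label{lem_subst}
Let $X$ be a word, and let $J\neq I$.
\begin{enumerate}
\item If $J$ does not meet $I$, then a substitution at $J$ changes neither the middle words and types of the transverse $I$-passages, nor $\Phi_I$.
\item Suppose that $J$ meets $I$ and that $X$ has a $J$-passage of length at least $3$ which does not face $I$. Then $X$ has a transverse $I$-passage of length at most $1$. Moreover, a substitution in this $J$-passage does not change $\Phi_I$, provided that the new passage does not face $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), both letters of $J$ are on the same side of $I$, and the claim is immediate.

For (2), let $(x,u,y)$ be the given $J$-passage. We show that $u$ contains a misplaced letter, and that the position of the first misplaced letter of $u$ depends only on the part of $X$ before $u$. We may assume for this purpose that no symbol before $u$ is misplaced, since otherwise $\Phi_I$ is determined before $u$.

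Suppose that $I\cap J=\emptyset$. Two consecutive letters of $u$ enclose an empty transverse $I$-passage. All letters of $u$ have the same position, and one of the two letters of $J$ is misplaced there.

Suppose that $I=\{a,b\}$ and $J=\{b,d\}$. Along $u$ the position alternates between two consecutive integers, which are determined before $u$. The letter $d$ is misplaced at exactly one of them, say $q$. If $u$ contains $dbd$, then $(d,b,d)$ is a transverse $I$-passage and $d$ occurs at both positions. Otherwise $u=bdb$, and $x$ lies on the side of $J$ which does not contain $a$. Then $x\notin I$, and $x$ and $d$ are on the same side of $I$. Hence $(x,b,d)$ is a transverse $I$-passage, and $d$ is misplaced since $x$ is not. In both cases the first misplaced letter has position $q$.
\end{proof}

A word, or a compatible pair, is \emph{long at $I$} if it has an $I$-passage of length at least $4$. It is \emph{thick at $I$} if it has transverse $I$-passages, and all of them have length at least $3$.

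\begin{cor}\label{cor_thick}
If a simple loop or a compatible pair is long at $I$, then it is thick at $I$. If it is thick at $I$ and $J$ meets $I$, then it is not long at $J$, so its $J$-types lie in $[-3,3]$.
\end{cor}

\begin{proof}
The first claim follows from Proposition~\ref{prop_strip}~(1) and~(2). The second follows from Lemma~\ref{lem_subst}~(2), since a passage of length at least $4$ does not face $I$.
\end{proof}

Restrictions of this kind on the subwords of simple loops are due to O'Brien~\cite{OBrien} and, as reported there, to unpublished work of Kluitmann.

\section{Removing one braid relation}\label{sec_2}

Let $(W,S)$ be a Coxeter system with $S=\{s_1,\dots,s_n\}$. For $J=\{a,b\}$, let $m_J$ be the order of $ab$. In this section $(W,S)$ is of \emph{extra-large type}, that is, $4\leq m_J\leq\infty$ for all $J$. We fix a subset $I$ with $m:=m_I<\infty$, and we let $W'$ be the Coxeter group obtained by replacing $m_I$ by $\infty$. We have surjections $U\to W'\to W$.

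Let $H$ be the group generated by the $\sigma_J^{m_J}$ with $m_J<\infty$. Two words in $J$ have the same image in $W$ exactly when their values under $\iota$ are congruent modulo $2m_J$. Hence, by Lemma~\ref{lem_twist}, the action of $H$ does not change the image of a word in $W$. O'Brien~\cite{OBrien} uses this group, together with Tits' solution of the word problem, to study dual Artin groups, and Lemma~\ref{lem_tits} below follows his method. We need more precise information, for pairs of loops and adapted to $I$.

For each $J$ with $m_J<\infty$, define an interval $\Omega_J$ of length $2m_J$ by
$$\Omega_J=[-m_J,\,m_J]\ \text{ if $m_J$ is odd},\qquad \Omega_J=[-m_J+1,\,m_J+1]\ \text{ if $m_J$ is even},$$
with one exception. If $m_J=4$, if $J$ shares exactly one letter with $I$, and if the transverse $J$-passages facing $I$ have type $-3$, then we set $\Omega_J=[-5,3]$. Every $\Omega_J$ contains $[-3,3]$. We write $\Omega_I=[M-2m,M]$, so that $M\geq 5$ and $M-2m\leq -3$. A simple loop or a compatible pair is \emph{normal} if its $J$-types lie in $\Omega_J$ whenever $m_J<\infty$.

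\begin{lemma}\label{lem_normal}
The $H$-orbit of a compatible pair contains a normal pair.
\end{lemma}

\begin{proof}
Choose a pair of minimal total length in the orbit, and let $m_J<\infty$. If all its $J$-types were at least $m_J$, with one of them larger, then $\sigma_J^{-m_J}$ would shorten it. The same holds with opposite signs. By Proposition~\ref{prop_strip}~(2), the $J$-types therefore have absolute value at most $m_J$ if $m_J$ is odd, and at most $m_J+1$ if $m_J$ is even.

Suppose that they do not all lie in $\Omega_J$. Then $m_J$ is even and, again by Proposition~\ref{prop_strip}~(2), they lie in $\varepsilon\{m_J-1,m_J,m_J+1\}$, where $\varepsilon$ is the sign for which $\varepsilon(m_J-1)$ is an endpoint of $\Omega_J$. Applying $\sigma_J^{-\varepsilon m_J}$ moves them into $\Omega_J$. The pair is thick at $J$ before and after this operation. Hence, for $K$ meeting $J$, the $K$-types lie in $[-3,3]$ before and after, by Corollary~\ref{cor_thick}. For the other $K\neq J$ they are unchanged, by Lemma~\ref{lem_subst}~(1). We can thus treat the offending subsets $J$ one after the other.
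\end{proof}

Let $X$ be a normal simple loop. By Corollary~\ref{cor_thick}, the subsets at which $X$ is long do not meet one another. Its $J$-passages have length at most $m_J+1$. A \emph{modification} of $X$ is a word obtained by choosing some $J$-passages of length $m_J$ or $m_J+1$, for various $J$, and replacing each middle word by the other word in $J$ with the same image in $W$ and of length $m_J$ or $m_J-1$ respectively. Each replacement is a substitution at a subset where $X$ is long. It keeps the passage transverse and changes its type by $\pm 2m_J$.

The exception in the definition of $\Omega_J$ guarantees the following:
\begin{equation}\label{eq_face}
\text{no passage which is replaced faces $I$, either before or after the replacement.}
\end{equation}
Indeed, length $3$ arises only when $m_J=4$ and a passage of length $5$ is replaced. The new type is then the endpoint $\pm3$ of $\Omega_J$, and this is not the type of the passages facing $I$.

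\begin{lemma}\label{lem_tits}
Let $X$ be a normal simple loop. Every $S$-reduced expression of the image of $X$ in $W$ is a modification of $X$.
\end{lemma}

\begin{proof}
Let $E$ be the set of modifications in which every $J$-passage of length $m_J+1$ has been replaced. The subsets at which $X$ is long are disjoint, so no element of $E$ has two equal consecutive letters. By Tits' theorem~\cite{Tits}, an expression is reduced if no sequence of braid moves creates two equal consecutive letters, and any two reduced expressions of an element are related by braid moves. It thus suffices to show that $E$ is stable under braid moves.

Let $V\in E$ contain an alternating subword in a subset $K$, of length $m_K\geq 4$. If $X$ is long at $K$, then this subword is the whole middle word of a $K$-passage coming from one of length $m_K$ in $X$. The braid move therefore gives an element of $E$.

Suppose that $X$ is not long at $K$. The subword does not occur in $X$, so $K$ shares a letter $b$ with a subset $J$ at which $X$ is long. Writing $K=\{b,d\}$, we see that $V$ contains $dbd$, which gives a transverse $J$-passage of length $1$. But $X$ is thick at $J$, and so is $V$ by Lemma~\ref{lem_subst}~(1). This is a contradiction.
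\end{proof}

From now on we write $\sigma=\sigma_I$ and $\Phi=\Phi_I$, and types are $I$-types. Two normal simple loops are \emph{opposite} if neither avoids $I$, all types of one equal $M$, and all types of the other equal $M-2m$.

\begin{prop}\label{prop_compare}
Let $X,X'$ be normal simple loops with the same image in $W$.
\begin{enumerate}
\item Suppose that they are opposite, with $X$ of type $M$. Then $\sigma^{-m}(X)$ and $X'$ have the same image in $W'$, as do $X$ and $\sigma^m(X')$, and $\Phi(X)=\Phi(X')+2m$.
\item Suppose that they are not opposite. Then they have the same image in $W'$, and either both avoid $I$ or $\Phi(X)=\Phi(X')$. If moreover $X$ is thick at $I$, then $X'$ has the same types as $X$, and $\sigma^k(X)$ and $\sigma^k(X')$ have the same image in $W'$ for all $k$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem_tits}, there is a word $V$ which is a modification of both $X$ and $X'$.

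Suppose first that neither loop is thick at $I$. Then they are not opposite, and neither is long at $I$. So no replacement takes place at $I$, and $X,V,X'$ have the same image in $W'$. By~\eqref{eq_face} and Lemma~\ref{lem_subst}, no replacement changes $\Phi$, or whether it is defined.

By symmetry, we may now suppose that $X$ is thick at $I$. Then $X$ is not long at any subset meeting $I$, so $V$ is thick at $I$. If $X'$ were long at a subset $J$ meeting $I$, then by~\eqref{eq_face} the word $V$ would have a $J$-passage of length at least $3$ not facing $I$. By Lemma~\ref{lem_subst}~(2), this contradicts the thickness of $V$. Hence every replacement takes place at $I$ or at a subset which does not meet $I$. We can therefore write
$$X=w_0u_1w_1\cdots u_rw_r,\qquad X'=w_0'u_1'w_1'\cdots u_r'w_r',$$
where the $u_i$ and $u_i'$ are the middle words of the transverse $I$-passages. The words $w_i$ and $w_i'$ are related by replacements at subsets other than $I$ and not meeting $I$, so they have the same image in $W'$. Corresponding passages begin on the same side of $I$, and their types $\tau_i,\tau_i'$ are congruent modulo $2m$.

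Both $\tau_i$ and $\tau_i'$ lie in $\Omega_I$, so they are either equal or the two endpoints of $\Omega_I$. Suppose that $\tau_i=M$ and $\tau_i'=M-2m$ for some $i$. By Proposition~\ref{prop_strip}~(2), for every $j$ we have
$$\tau_j\geq M-2>M-2m+2\geq\tau_j'.$$
Hence $\tau_j=M$ and $\tau_j'=M-2m$ for all $j$. The same argument applies with the endpoints exchanged. Thus either $X$ and $X'$ are opposite, or $u_i=u_i'$ for all $i$. By Lemma~\ref{lem_twist}, powers of $\sigma$ change only the $u_i$ and $u_i'$, and all the claims follow.
\end{proof}

\begin{prop}\label{prop_square}
Let $(X_{ij},Y_{ij})$, for $i,j\in\{1,2\}$, be four compatible pairs. Assume that $X_{i1}$ and $X_{i2}$ have the same image in $W$ for each $i$, and that $Y_{1j}$ and $Y_{2j}$ have the same image in $W$ for each $j$. Then each pair can be replaced by a pair in its $H$-orbit so that these four equalities hold in $W'$.
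\end{prop}

\begin{proof}
Place the four pairs on the edges of a square, so that at each corner we find two loops with the same image in $W$. By Lemma~\ref{lem_normal}, we may assume that the pairs are normal. Call a corner \emph{bad} if its two loops are opposite. Among all choices of normal pairs in the four orbits, take one with the fewest bad corners. If there is no bad corner, we conclude by Proposition~\ref{prop_compare}~(2). So let $A$ be a bad corner.

\emph{Step 1: if $N$ is adjacent to $A$, then $N$ is not bad and its loops do not avoid $I$.} Suppose otherwise. On the edge $AN$, the loop of $N$ either avoids $I$ or has a single type, which is an endpoint of $\Omega_I$. By Proposition~\ref{prop_strip}~(2), all types of the pair on $AN$ are then equal to one and the same endpoint. Apply $\sigma^{\pm m}$ to this pair so as to move them to the other endpoint.

The new pair is thick at $I$, so it is normal by Corollary~\ref{cor_thick} and Lemma~\ref{lem_subst}~(1). The corner $A$ is no longer bad. The corner $N$ is not bad either: its loop is unchanged if it avoids $I$, and otherwise its two loops now have the same type. The other corners are unaffected. This contradicts our choice.

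Name the corners $A,B,C,E$ in cyclic order, so that the loop of $A$ on the edge $AB$ has type $M$.

\emph{Step 2: the case where $C$ is bad or its loops avoid $I$.} By Step 1 and Proposition~\ref{prop_strip}~(2), the loop of $B$ on $AB$ has at least one type, and all its types are at least $M-2\geq3$. It is thus thick at $I$. By Proposition~\ref{prop_compare}~(2), the loop of $B$ on $BC$ has the same types. If $C$ is bad, then its loop on $BC$ has type $M$, because $M-2m\leq-3$.

Apply $\sigma^{-m}$ to the pairs on $AB$ and $BC$. The two loops at each corner now have the same image in $W'$. At $A$, and at $C$ if it was bad, this is Proposition~\ref{prop_compare}~(1). At $B$ it is the last assertion of Proposition~\ref{prop_compare}~(2). At $E$, and at $C$ if its loops avoid $I$, nothing has changed, and the corner was not bad. The proposition is proved in this case.

\emph{Step 3: the remaining case does not occur.} In that case $A$ is the only bad corner, and none of the eight loops avoids $I$. Consider
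$$\delta=\sum_{i,j\in\{1,2\}}(-1)^{i+j}\bigl(\Phi(Y_{ij})-\Phi(X_{ij})\bigr).$$
By Proposition~\ref{prop_strip}~(3), the four differences lie in one interval of length $2$. Two are counted positively and two negatively, so $|\delta|\leq 4$. On the other hand, the two loops at each corner occur in $\delta$ with opposite signs. By Proposition~\ref{prop_compare}, the corners $B,C,E$ contribute $0$ and the corner $A$ contributes $\pm2m$. Hence $|\delta|=2m\geq 8$, a contradiction.
\end{proof}

\section{Application: the lattice property in extra-large type}\label{sec_3}

Let $(W,S)$ be a Coxeter system with $S=\{s_1,\dots,s_n\}$, let $T$ be its set of reflections, and let $\ell_T$ be the length function with respect to $T$. The absolute order is defined by $u\leq_T v$ when $\ell_T(u)+\ell_T(u^{-1}v)=\ell_T(v)$. After renumbering $S$, any given Coxeter element is $c=s_1\cdots s_n$, and $\ell_T(c)=n$ by~\cite{Dyer}. The interval $[1,c]_T$ is the poset of generalized noncrossing partitions.

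This poset is a lattice when $W$ is finite~\cite{Dual,BW} or universal~\cite{Bessis_free}. Among the irreducible affine groups, it is a lattice in types $\widetilde C_n$ and $\widetilde G_2$, and in type $\widetilde A_n$ for suitable $c$, but in no other case~\cite{Dig1,Dig2,McCammond}. Delucchi, Paolini and Salvetti proved that it is a lattice in rank three~\cite{DPS}. Gobet extended this to all intervals of length three in the absolute order, and asked for which $(W,S)$ and $c$ the poset $[1,c]_T$ is a lattice~\cite[Theorem 2.2 and Question 2.1]{Gobet_dih}. He later found an infinite family of counterexamples in rank four~\cite{Gobet_moved}; that paper lists no positive case beyond those above. McCammond announced a dual Garside structure when all labels are at least $6$~\cite[Theorem 4.11]{McCammond_intro}, but according to~\cite{OBrien} no complete proof has appeared.

The following theorem answers Gobet's question in extra-large type, with no bound on the length of the interval. In particular it proves McCammond's statement.

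\begin{theorem}[Lattice property in extra-large type]\label{thm_main}
Let $(W,S)$ be a Coxeter system of finite rank in which $st$ has order at least $4$, possibly infinite, for all distinct $s,t\in S$. Then $[1,c]_T$ is a lattice for every Coxeter element $c$.
\end{theorem}

\begin{proof}
The poset is bounded and has finite height. It therefore suffices to show that, whenever $u_1,u_2,v_1,v_2\in[1,c]_T$ satisfy $u_i\leq_T v_j$ for all $i,j$, there is $w$ with $u_i\leq_T w\leq_T v_j$ for all $i,j$. Indeed, any two minimal upper bounds of two given elements then coincide, and so do any two maximal lower bounds. The claim is clear if some $u_i$ equals $1$ or some $v_j$ equals $c$, so we exclude these cases.

We argue by induction on the number of subsets $I$ with $m_I<\infty$. If there is none, then $W$ is universal and $[1,c]_T$ is a lattice by~\cite{Bessis_free}. Otherwise choose such an $I$ and define $W'$ as in Section~\ref{sec_2}. Let $T'$ be the set of reflections of $W'$, and let $c'=s_1\cdots s_n\in W'$. By induction, $[1,c']_{T'}$ is a lattice. The projection $W'\to W$ sends $T'$-reduced expressions of $c'$ to $T$-reduced expressions of $c$. It thus induces an order-preserving map $[1,c']_{T'}\to[1,c]_T$.

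Set $k_j=v_j^{-1}c$. We have
$$c=u_i\cdot(u_i^{-1}v_j)\cdot k_j=u_i\cdot k_j\cdot(k_j^{-1}u_i^{-1}v_jk_j),$$
and the reflection lengths add up in both products. So some $T$-reduced expression of $c$ begins with one of $u_i$, followed by one of $k_j$. By a theorem of Igusa and Schiffler~\cite[Theorem 1.4]{IS}, the Hurwitz action is transitive on the $T$-reduced expressions of $c$. Equivalently, each of them is the image in $W$ of $(\beta(x_1),\dots,\beta(x_n))$ for some braid automorphism $\beta$. Hence there is a compatible pair $(X_{ij},Y_{ij})$ with image $(u_i,k_j)$ in $W$.

By Proposition~\ref{prop_square}, we may assume that the image of $(X_{ij},Y_{ij})$ in $W'$ has the form $(u_i',k_j')$, where $u_i'$ depends only on $i$ and $k_j'$ only on $j$. Since the pair is compatible, we have $c'=u_i'\,k_j'\,r_{ij}$ for some $r_{ij}$, with reflection lengths adding up. Set $v_j'=c'k_j'^{-1}$. Then $v_j'=u_i'\cdot(k_j'r_{ij}k_j'^{-1})$, so $u_i'\leq_{T'}v_j'\leq_{T'}c'$ for all $i,j$. Moreover $u_i'$ and $v_j'$ project to $u_i$ and $v_j$. The image in $W$ of the join of $u_1'$ and $u_2'$ is the required element $w$.
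\end{proof}

\begin{cor}\label{cor_garside}
Every Artin--Tits group of extra-large type and finite rank is a quasi-Garside group. More precisely, each Coxeter element $c$ gives it a quasi-Garside structure with lattice of simple elements $[1,c]_T$.
\end{cor}

\begin{proof}
When $[1,c]_T$ is a lattice, the interval group $G([1,c]_T)$ is a quasi-Garside group with this lattice of simple elements~\cite[Theorem 5.4]{Dig1}. When all labels are at least $4$, the group $G([1,c]_T)$ is isomorphic to the Artin--Tits group of $(W,S)$, for every $c$, by~\cite[Theorem A]{OBrien}.
\end{proof}

Commuting generators cannot be allowed in Theorem~\ref{thm_main}, however large the other labels are. The next statement is due to Digne~\cite{Dig1} in type $\widetilde A_3$. Gobet~\cite{Gobet_moved} proved it when two opposite edges of the square have odd labels and the other two have equal labels. We show that no such condition is needed.

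\begin{prop}\label{prop_fail}
Let $S=\{p,q,r,s\}$, with $pq=qp$ and $rs=sr$, the other four labels being arbitrary elements of $\{3,4,\dots,\infty\}$. Let $c=pqrs$. Then $[1,c]_T$ is not a lattice.
\end{prop}

\begin{proof}
Set $t_1=psp$, $t_2=qrq$, $z_1=rpr$ and $z_2=sqs$. We have
$$c=q\,t_1\,r\,z_1=t_1\,p\,z_2\,r=t_2\,q\,z_1\,s=p\,t_2\,s\,z_2,$$
so $t_i\leq_T cz_j\leq_T c$ for all $i,j$. Suppose that $[1,c]_T$ is a lattice. Since $t_1\neq t_2$ and $z_1\neq z_2$, the join of $t_1$ and $t_2$ has reflection length $2$. Write it as $t_1t_1'=t_2t_2'$ with $t_1',t_2'\in T$. These four reflections generate a dihedral reflection subgroup~\cite[Lemma 1.7]{Gobet_dih}, so their roots span a plane $\Pi$ in the geometric representation.

Set $a_{xy}=2\cos(\pi/m_{\{x,y\}})$. Let $\varphi$ be the Euler form of $c$. On simple roots, $\varphi(\alpha_x,\alpha_y)$ equals $0$, $1$ or $-a_{xy}$ according to whether $x$ comes before $y$, equals $y$, or comes after $y$ in $pqrs$. For any $T$-reduced expression $r_1\cdots r_4$ of $c$, one has $\varphi(\alpha_{r_i},\alpha_{r_i})=1$ and $\varphi(\alpha_{r_i},\alpha_{r_j})=0$ for $i<j$~\cite[Section 3.1]{Gobet_moved}. Hence $\varphi|_\Pi$ has determinant $1$ in the basis $(\alpha_{t_1},\alpha_{t_1'})$, and so it has positive determinant in every basis. But in the basis formed by $\alpha_{t_1}=\alpha_s+a_{ps}\alpha_p$ and $\alpha_{t_2}=\alpha_r+a_{qr}\alpha_q$, its determinant is $1-a_{pr}a_{ps}a_{qr}a_{qs}\leq0$. This is a contradiction.
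\end{proof}

The only uniform lower bound on the labels left undecided by Theorem~\ref{thm_main} and Proposition~\ref{prop_fail} is $3$. We have not been able to settle it.

\begin{question}
Is $[1,c]_T$ a lattice whenever all labels are at least $3$?
\end{question}

\begin{rmq}
The answer is positive in rank three~\cite{DPS,Gobet_dih}. Section~\ref{sec_1} does not depend on the labels, and the final contradiction in Proposition~\ref{prop_square} only requires $2m>4$. The difficulty lies in Proposition~\ref{prop_compare}. If $m_J=3$ and $J$ shares a letter with $I$, then braid moves can overlap, and a braid move at $J$ can involve a passage facing $I$ and change $\Phi_I$. When $m_J=4$, the latter problem is avoided by the choice between $[-3,5]$ and $[-5,3]$. When $m_J=3$, both endpoints of $[-3,3]$ have absolute value $3$, and no such choice is available.
\end{rmq}

\end{document}
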